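\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathcal D}
\def\B{\mathcal B}
\def\N{\mathcal N}
\def\LL{\mathcal L}
\def\E{\mathcal E}
\def\G{\Gamma}
\def\eb{\varepsilon}
\def\la{\lessapprox}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Op{\operatorname{Op}}
\def\Fl{\operatorname{Fl}}
\def\divv{\operatorname{div}}
\def\rot{\operatorname{curl}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial growth for the Navier--Stokes equations]{Polynomial growth of infinite energy solutions for the Navier--Stokes equations in $\R^2$}
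\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the unforced Navier--Stokes equations in the plane with bounded initial velocity are known to grow at most linearly in time. We prove that polynomial growth does occur: there are $\sigma>0$ and a smooth bounded initial velocity, even one tending to zero at infinity, such that the uniformly local $L^2$-norm of the solution exceeds $t^\sigma$ for all large $t$. We also obtain superlinear lower bounds for the damped equations and for bounded time-dependent forces. The growth is produced by thin viscous vortex layers which follow a concentrating vortex sheet for a number of turnover times that is a power of the Reynolds number. The Kelvin--Helmholtz instability of the layers is controlled by a Carleman estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}
We consider the system
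\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u,\nabla_x)u=\Delta_xu-\alpha u+\nabla_xp+g,\\
\divv u=0,\quad u\big|_{t=0}=u_0,
\end{cases}
\end{equation}
in $\R^2$, where $\alpha\ge0$ and $u_0$ is bounded, but may have infinite energy. Solutions are understood in the mild sense, which fixes the pressure. Our main concern is the classical case $\alpha=0$, $g=0$, and the question of how much energy can gather in a ball of unit size. This amount is measured by the uniformly local norm
$$
\|u\|_{L^2_b}:=\sup_{x_0\in\R^2}\|u\|_{L^2(B^1_{x_0})}\le\sqrt\pi\,\|u\|_{L^\infty}.
$$

The upper bounds have been improved several times. Global existence, with a double exponential estimate, is due to Giga, Matsui and Sawada \cite{GMS}, and a single exponential estimate to Sawada and Taniuchi \cite{ST}. Zelik \cite{Z} used weighted energy estimates to prove dissipativity for $\alpha>0$ and the polynomial bound $C(1+t)^5$ for $\alpha=0$, with a force allowed. For $g=0$, this method was refined by Gallay \cite{G} (see also \cite{CZ}) to give
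\begin{equation}\label{upper}
\|u(t)\|_{L^\infty}\le C\|u_0\|_{L^\infty}\Big(1+t\min\big\{\|\rot u_0\|_{L^\infty},\|u_0\|_{L^\infty}^2\big\}\Big).
\end{equation}
On the other hand, Gallay and Slijep\v cevi\'c \cite{GS} showed that solutions which are periodic in one direction stay bounded. Finding the true rate of growth is posed as an open problem in \cite{Z}, and \cite{G} asks whether the local energy can be estimated, uniformly in time, through the initial energy density. As far as we know, no lower bound of power type has been available, so that \eqref{upper} might have been very far from the truth.

The main result of the paper (Theorem \ref{main}) is that the worst possible growth is indeed polynomial. Namely, {\it there exist $\sigma>0$ and a divergence free $u_0\in C_b^\infty(\R^2)$, tending to zero as $|x|\to\infty$, such that the solution of \eqref{NS} with $\alpha=0$ and $g=0$ satisfies}
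\begin{equation}\label{lower}
\|u(t)\|_{L^2_b}\ge t^\sigma\quad\text{\it for all sufficiently large }t.
\end{equation}
The same construction shows that the dissipative estimate for the damped equations cannot be linear in the initial data, and that bounded time-dependent forces can produce velocities of size $T^{1+\sigma}$ in time $T$. Our exponent $\sigma$ is small, and we do not decide whether the exponent $1$ in \eqref{upper} is optimal.

The main obstacle can be read off from \eqref{upper}. To amplify the velocity by a factor $\mathsf A$, a flow needs at least $c\mathsf A$ turnover times $\|\rot u_0\|_{L^\infty}^{-1}$, and over this period the usual stability estimates lose at least a factor $e^{c\mathsf A}$. A comparison with an Euler flow by the Gronwall inequality therefore stops when $\mathsf A$ is the logarithm of the Reynolds number. We have to follow a strongly unstable viscous flow for much longer.

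Our flow is modelled on a self-similar vortex sheet whose strength at one point blows up like a small power of the remaining time. We replace the sheet by a layer of thickness $h$ and vorticity $1/h$, and stop at time $h^\beta$ before the singularity. Perturbations of this layer may grow like $e^{c/h}$, so we do not solve an initial value problem for it. Instead, we construct a right inverse of the linearized operator on the whole time interval, in spaces of functions analytic in a shrinking strip, and let it select the initial data. Long waves grow faster than the strip shrinks and have to be integrated backward in time, whereas short waves have to be integrated forward. At the wave number separating the two ranges the operator is not elliptic, and solvability depends on the sign of a Poisson bracket. The compression of the layer gives the right sign near the singular point, and a suitable shape of the strip gives it elsewhere. With this right inverse, a polynomially small viscosity can be taken into account up to an error which is small enough to survive the Gronwall inequality.

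Several ingredients have a history. The elliptic nature of the Birkhoff--Rott equation, and its use for producing singular sheets, are known from Duchon and Robert \cite{DR}, Caflisch and Orellana \cite{CO} and Wu \cite{W}. Self-similar sheets with power-law circulation were computed by Pullin and Phillips \cite{PP}, and rolled-up ones were constructed in \cite{SWZ}. Thin Euler layers converging to analytic sheets were obtained by Cauchy--Kovalevskaya arguments in \cite{BP,CLS,EFM}; the description of a layer by a family of curves with only tangential analyticity appears in \cite{EFM}. The dispersion relation of a flat layer is Rayleigh's \cite{R}, and proving solvability from the sign of a bracket is H\"ormander's method \cite{H}. What we add is a quantitative construction of viscous layers which persist until polynomially close to the blow-up of the sheet.

The plan is the following. The sheet and the function spaces are introduced in Section \ref{s2}, and the equations of a layer in Section \ref{s3}. The linearized problem is solved in Section \ref{s4}. Inviscid and viscous layers are constructed in Sections \ref{s5} and \ref{s6}. In Section \ref{s7} we derive \eqref{lower} and its damped and forced analogues. The self-similar profile is found in the Appendix.

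\section{Preliminaries I: A concentrating vortex sheet}\label{s2}
We identify $\R^2$ with $\C$. For a holomorphic function we put $f^*(\zeta)=\overline{f(\bar\zeta)}$, and we call $f$ {\it real} if $f^*=f$. The construction depends on a small constant $\beta>0$ and a parameter $h\to0$. We set
$$
\delta=h^\beta,\qquad R=h^{-2},\qquad N=\delta^{-2},\qquad I=[-1,-\delta],\qquad \tau=-t.
$$
The constants $C$, $c$ and those in $O(\cdot)$ and $\asymp$ are independent of $\beta$ and $h$. We write $f\la g$, or $f=O_*(g)$, if $|f|\le\delta^{-C}g$ for all small $h$. Thus $N$, $R^{C\beta}$, $\log R$ and $1/\tau$ (for $t\in I$) are all $\la1$. The number $\beta$ is fixed after all the constants $C$, so a factor $O_*(h^c)$ is small.

A curve $z(\G,t)$ carrying the vorticity $2\,d\G$ moves according to the Birkhoff--Rott equation
$$
\partial_tz^*=\B(z),\qquad \B(z)(\G):=\frac1{\pi i}\,{\rm p.v.}\!\int\frac{d\G'}{z(\G)-z(\G')}.
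$$
If $z$ is holomorphic and injective between two contours $C_+$ and $C_-$ lying above and below the real axis, the Plemelj formula gives the analytic continuation
\begin{equation}\label{BR}
\B(z)(\G)=\pm\frac1{z_\G(\G)}+\frac1{\pi i}\int_{C_\mp}\frac{d\G'}{z(\G)-z(\G')},\qquad \pm\Im\G\ge0.
\end{equation}
For unbounded curves we only use the derivative of this formula, in which the integral converges absolutely. Let $\Sigma=\{|\Im\zeta|<\frac12(1+|\Re\zeta|)\}$.

\begin{proposition}\label{profile}
For small $\beta>0$ there are $q=(1-i)\beta+O(\beta^2)$ and an odd holomorphic function $Z$ on $\Sigma$ with
\begin{equation}\label{Z}
Z'(0)=1,\qquad \frac{Z''}{Z'}=\frac{q\zeta}{1+\zeta^2}+O\big(\beta^2(1+|\zeta|)^{-3/2}\big),
\end{equation}
such that $z^0(\G,t)=\tau^{a(1+q)}Z(\G/\tau^a)$, where $a=(1+2\Re q)^{-1}$, satisfies $\partial_tz^{0*}_\G=\partial_\G\B(z^0)$ for $t<0$.
\end{proposition}
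The proof is given in the Appendix. The strength $2/|z^0_\G|$ of this sheet at $\G=0$ equals $2\tau^{-a\Re q}$ and blows up as $t\to0$.

We record a consequence of \eqref{Z}. The function $Z_1=Z/\zeta=Z'(1+O(\beta))$ is even, and $|Z_1'/Z_1|\le C\beta/(1+|\zeta|)$. For $|\zeta'|\le|\zeta|$ this gives
\begin{equation}\label{chord0}
Z(\zeta)-Z(\zeta')=Z_1(\zeta)\Big[\zeta-\zeta'+\zeta'\Big(1-\frac{Z_1(\zeta')}{Z_1(\zeta)}\Big)\Big]=Z_1(\zeta)(\zeta-\zeta')(1+O(\beta)).
\end{equation}
Indeed, $|1-Z_1(\zeta')/Z_1(\zeta)|$ is at most $C\beta|\zeta-\zeta'|/(1+|\zeta|)$ if $|\zeta-\zeta'|\le c(1+|\zeta|)$, and at most $C\beta(1+|\zeta|)/(1+|\zeta'|)$ otherwise. Taking $C_\pm=\{\Im\zeta=\pm\frac14(1+|\Re\zeta|)\}$ in \eqref{BR}, we get
\begin{equation}\label{Bdecay}
|\partial_\zeta\B(Z)|\le C(1+|\zeta|)^{-1+C\beta}\quad\text{on }\Sigma.
\end{equation}

Next, we close the sheet at distance $R$. For $\G\in\C/2\pi R\mathbb Z$, represented with $|\Re\G|\le\pi R$, put
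$$
\ell=\tau^a+|\Re\G|,\qquad \zeta=2R\tau^{-a}\sin(\G/2R),\qquad Y=1+|\zeta|.
$$
Even functions of $\zeta$ are periodic in $\G$. We denote by $d(\G,\G')$ the distance modulo $2\pi R$.

\begin{lemma}\label{closed}
There is a function $z(\G,t)$, $t\in I$, which is $2\pi R$-periodic and holomorphic in $\Sigma_t=\{|\Im\G|<c_0\ell\}$ and satisfies there
\begin{gather}
|z(\G)-z(\G')|\asymp d(\G,\G')(\ell+\ell')^{\Re q},\label{chord}\\
z_\G=\tau^{aq}Z'(\zeta)e^{i\G/R}(1+\vartheta),\qquad \vartheta=O(\beta),\quad |\vartheta_t|+|\vartheta_\G|\la R^{-1},\label{zG}\\
|z_t|+\ell|z_{\G\G}|+\ell|z_{t\G}|\la1,\qquad z_t^*-\B(z)\la R^{-1}.\label{zres}
\end{gather}
\end{lemma}
\begin{proof}
The absolute constant $c_0$ may be decreased finitely many times, and $C_\pm=\{\Im\G=\pm c_0\ell/2\}$. By \eqref{Bdecay}, $\partial_t\partial_\G^kz^0\la\ell^{-k}$ for $k\le2$ and $|\G|\le CR$. Let
$$
z^1=e^{i\G/2R}z^0\big(2R\sin(\G/2R),t\big)=-iR(e^{i\G/R}-1)\,\tau^{aq}Z_1(\zeta).
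$$
The argument used in \eqref{chord0} gives \eqref{chord} for $z^1$, and differentiation gives \eqref{zG} and the first part of \eqref{zres}. Moreover, for $|\Re\G|\le\pi R$,
$$
\ell^{-1}|\partial_\G(z^1-z^0)|+|\partial^2_\G(z^1-z^0)|+|\partial_t\partial_\G(z^1-z^0)|\la R^{-1}.
$$
Hence the integrands in $\partial_\G\B(z^1)$ and $\partial_\G\B(z^0)$ differ by $O_*(R^{-1}(\ell+\ell')^{-1})$, and the part $|\Re\G'|>\pi R$ of the second integral is $O_*(R^{-1})$. So the periodic function $e=\B(z^1)^*-z^1_t$ satisfies $e_\G\la R^{-1}$. The domains $\Sigma_t$ decrease with $t$, and we may set $z=z^1+\int_{-1}^te\,dt'$. Then $\partial_\G(z-z^1)\la R^{-1}$, the estimates already obtained persist, and $z_t^*-\B(z)=\B(z^1)-\B(z)\la R^{-1}$ by \eqref{BR}.
\end{proof}

Let $j=z_\G z_\G^*$. Note that $j^{\pm1}\la1$. We measure analyticity in the variable
\begin{equation}\label{xi}
\xi(\G,t)=\mathsf c(t)\int_0^\G\tau^{1-a}\,Z'(\zeta)Z^{*\prime}(\zeta)\exp\big(\beta^{3/2}(1+\zeta^2)^{-1/4}\big)\,d\G,
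\end{equation}
where $\mathsf c(-1)=1$ and $\mathsf c(t)$ is such that the period $\xi(2\pi R,t)$ does not depend on $t$. The role of the exponential factor will be seen in Lemma \ref{bracket}. We write
$$
\D=\partial_t\big|_{\G}=\partial_t\big|_\xi+b\,\partial_\xi,\qquad b=\D\xi,\qquad \mu=\xi_\G/j.
$$
The functions $b$ and $\mu$ are real, and $j^{-1}\partial_\G=\mu\partial_\xi$.

\begin{lemma}\label{gauge}
The map \eqref{xi} has a holomorphic inverse on a strip $|\Im\xi|<c_1\tau$. In this strip $|\zeta_\xi|\le C/\tau$ and
\begin{equation}\label{g1}
|\mu-1|+\tau|b_\xi|+\tau|\partial_\xi\log z_\G|+\tau|\D\log z_\G|\le C\beta.
\end{equation}
More precisely, with $\E=\beta^2Y^{-1/2}+\beta^{3/2}Y^{-3/2}+h^{1/2}$,
\begin{equation}\label{g2}
\begin{aligned}
\tau b_\xi&=-\frac{2\beta}{1+\zeta^2}-\tfrac12\beta^{3/2}Y^{-1/2}+O(\E),&\quad \tau^2b_{\xi\xi}&=O(\beta Y^{-2}+\E),\\
\tau^2\D b_\xi&=-\tfrac14\beta^{3/2}Y^{-1/2}+O(\beta Y^{-2}+\E),&&\\
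\tau\D\log\mu&=-\tfrac12\beta^{3/2}Y^{-1/2}+O(\E),& \tau\mu_\xi&=O(\E).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Let $G=(1+\zeta^2)^{-1/4}$. Since $\D\zeta=a\zeta/\tau$ and $1-a=2a\Re q$, formula \eqref{Z} shows that the logarithmic time derivative of the integrand in \eqref{xi} is $\tau^{-1}\mathcal T(\zeta)$, where
$$
\mathcal T=-\frac{2\beta}{1+\zeta^2}+\beta^{3/2}\zeta G'+O(\beta^2Y^{-1/2})\quad\text{on }\Sigma.
$$
The next time derivative is $\tau^{-2}(\mathcal T+a\zeta\mathcal T')$. Both are $O_*(\ell^{-1/2})$, so $\mathsf c'$ and $\mathsf c''$ are $O_*(R^{-1/2})=O_*(h)$. On a disc of radius $c\tau^a$ centered at a real point, $\xi_\G$ equals, up to a factor $1+O(\beta)$, a positive constant which is at least $\tau^{1-a}$. This gives the inverse map and the bound for $\zeta_\xi$. In particular, $\Im\zeta$ is bounded in the strip, so that
$$
\zeta G'=-\tfrac12Y^{-1/2}+O(Y^{-3/2}),\qquad \zeta(\zeta G')'=\tfrac14Y^{-1/2}+O(Y^{-3/2}).
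$$
All the claims now follow from \eqref{zG} and the identities
$$
b_\xi=\D\log\xi_\G,\qquad \mu=\frac{\mathsf c\,e^{\beta^{3/2}G}}{(1+\vartheta)(1+\vartheta^*)}.\qedhere
$$
\end{proof}

\begin{definition}
Let $\rho_0\ll c_1$ be a small absolute constant, to be fixed in Section \ref{s4}. For $\rho\in[\rho_0,2\rho_0]$ put
$$
r=r(t)=\rho\tau(1-\beta\tau).
$$
For a periodic function $v$ holomorphic in $|\Im\xi|<r$, let $v^\pm(\xi)=v(\xi\pm ir)$, $\xi\in\R$, and
$$
|v|_\rho=\|v^+\|_{L^2}+\|v^-\|_{L^2},\quad |v|_{1,\rho}=|v|_\rho+|v_\xi|_\rho,\quad |v|_{\infty,\rho}=\sup_{|\Im\xi|<r}(|v|+|v_\xi|).
$$
The first two are Hardy space norms over one period. Their $L^2(I)$-norms in time are denoted by $\|v\|_\rho$ and $\|v\|_{1,\rho}$.
\end{definition}

Let $D=-i\partial_\xi$ and $\Pi=\chi(hD/N)$, where $\chi$ is an even cut-off function with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\mathcal P$ be the space of trigonometric polynomials with frequencies $|k|\le2N/h$. We will use the following Bernstein inequalities on $\mathcal P$: the above norms change by a bounded factor if $r$ is increased by $2h/N$, the operator $h\partial_\xi$ has norm $\la1$, and $|w|_{\infty,\rho}\la h^{-3/2}|w|_\rho$.

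\section{Preliminaries II: The equations of a thin layer}\label{s3}
We first introduce area preserving coordinates near the sheet. Let $n=i/z_\G^*$ and
$$
X(\G,y,t)=z+\mathsf s\,n,\qquad\text{where}\quad y=\mathsf s+\frac{\mathsf s^2}{4i}(n^*_\G n-n_\G n^*).
$$
For real $\G$ and $|y|\le h^{1/2}$ this map has Jacobian one, and it is injective by \eqref{chord}. In these coordinates a velocity field $u$ becomes the divergence free field $V=(V^\G,V^y)$ given by
\begin{equation}\label{V}
2iV^\G=(\tilde u-X_t^*)X_y-(u-X_t)X_y^*,\qquad 2iV^y=(u-X_t)X_\G^*-(\tilde u-X_t^*)X_\G,
\end{equation}
where $\tilde u=\bar u$. A graph $y=\eta(\G,t)$ moves with the fluid if $\D\eta=\Fl(V,\eta)$, where $\Fl(V,\eta):=(V^y-\eta_\G V^\G)|_{y=\eta}$. For any divergence free $V$,
\begin{equation}\label{flux}
\Fl(V,\eta_2)-\Fl(V,\eta_1)=-\partial_\G\int_{\eta_1}^{\eta_2}V^\G\,dy.
\end{equation}

For a pair $\eta=(\eta_-,\eta_+)$, consider the vorticity which equals $1/h$ in the layer $\eta_-<y<\eta_+$ and vanishes outside. We denote the corresponding field \eqref{V} by $V[\eta]$ inside the layer, by $V_+[\eta]$ for $y\ge\eta_+$ and by $V_-[\eta]$ for $y\le\eta_-$. These fields will be regarded as functions of $(\xi,s)$, where
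$$
y=\eta_s:=\tfrac{1-s}2\eta_-+\tfrac{1+s}2\eta_+ .
$$
Put $\varrho=(\eta_+-\eta_-)/2h$. A complex pair $\eta$, holomorphic in $|\Im\xi|\le r'$ with $\frac34\rho_0\tau\le r'\le3\rho_0\tau$, is called {\it admissible} if $|\eta_\pm|+|\partial_\xi\eta_\pm|+|\varrho-1|\le\delta^{C_0}$ there. Here $C_0$ is a large absolute constant.

\begin{lemma}\label{cont}
For $s\in[-1,1]$, the field $V[\eta]$ extends to a holomorphic function of $\xi$, $|\Im\xi|\le r'$, and of the admissible pair $\eta$, and $V[\eta]\la1$. In the strip $|\Im\xi|\le r'-h^4/4$ the same holds, with holomorphic dependence on $s$, for $\operatorname{dist}(s,[-1,1])\le h^4$, and also for $V_\pm[\eta]$ if $|s\mp1|\le h^4$. Moreover, $V_\pm[\eta]=V[\eta]$ at $s=\pm1$.
\end{lemma}
\begin{proof}
Let $z_s=X(\G,\eta_s)$ and $\tilde z_s=X^*(\G,\eta_s)$. These functions satisfy \eqref{chord}. For real data, the Biot--Savart law reads
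$$
\tilde u=\frac1{2\pi i}\int_{-1}^1\oint\frac{\varrho(\G')\,d\G'\,ds'}{z_s(\G)-z_{s'}(\G')}.
$$
Since $z_s-z_{s'}=(s-s')hn(1+O(\beta))$ and $\partial_\G z_{s'}=z_\G(1+O(\beta))$, the integrand has exactly one pole $\G'=\G_*$, and its $\xi$-coordinate is
\begin{equation}\label{pole}
\xi_*=\xi-i(s'-s)h(1+O(\beta)).
\end{equation}
For the root $\tilde\G_*$ of $\tilde z_{s'}(\G')=\tilde z_s(\G)$ the shift has the opposite sign. Moving the contour to the line $\Im\xi'=-\rho_0\tau/2$, we obtain
\begin{equation}\label{res}
\tilde u=\tilde U+\int_s^1\frac{\varrho}{\partial_\G z_{s'}}(\G_*)\,ds',\qquad
u=U-\int_{-1}^s\frac{\varrho}{\partial_\G\tilde z_{s'}}(\tilde\G_*)\,ds',
\end{equation}
where $\tilde U$ and $U$ are the Biot--Savart integrals for $\bar u$ and $u$ taken over that line. Outside the layer the limit of integration $s$ is replaced by $\pm1$.

Formulas \eqref{res} make sense for complex admissible $\eta$ and $0\le\Im\xi\le r'$, because the poles which occur in them lie below $\xi$. For the complex $s$ in the statement they lie at most $Ch^5$ above $\xi$. All terms are $\la1$ by \eqref{chord}. In the lower half of the strip we use the line $\Im\xi'=\rho_0\tau/2$ instead. The two definitions agree on the real axis for real $\eta$ and $s$, and hence for all $\eta$ and $s$ by analyticity.
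\end{proof}

We parametrize layers by a tangential and a normal displacement $w=(w_1,w_2)$:
$$
\eta_\pm[w]=jw_2\pm h(1-\partial_\G w_1).
$$
By \eqref{flux}, both boundaries move with a divergence free field $V$ if $\D w=\N(w;V)$, where
\begin{equation}\label{N}
\N(w;V)=\Big(\frac1{2h}\int_{\eta_-}^{\eta_+}V^\G dy,\ \ \frac1{2j}\sum_\pm\Fl(V,\eta_\pm)-w_2\D\log j\Big),\qquad\eta=\eta[w].
\end{equation}
Set $\N(w)=\N(w;V[\eta[w]])$ and let $\LL=\N'(0)$. If $w\in\mathcal P$ and $|w|_{\infty,\rho}\le\delta^{C_1}$ with $C_1$ large, then $\eta[w]$ is admissible for $r'=r+h/N$.

\begin{lemma}\label{nonlin}
We have $|\N(0)|_\rho\la h$. For $w,\tilde w\in\mathcal P$ with $|w|_{\infty,\rho}\le\frac12\delta^{C_1}$,
\begin{equation}\label{quad}
|\LL\tilde w|_\rho\la|\tilde w|_{1,\rho},\qquad |(\N'(w)-\LL)\tilde w|_\rho\la|w|_{\infty,\rho}|\tilde w|_{1,\rho}.
\end{equation}
\end{lemma}
\begin{proof}
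For $w=0$ the line of integration in \eqref{res} can be moved further, to $C_-$. Comparing with \eqref{BR} and using \eqref{chord} and \eqref{zres}, we find
\begin{equation}\label{base}
\tilde u-X_t^*=-s/z_\G+O_*(h/\ell+1/R),\qquad V=(-s/j,0)+O_*(h/\ell+1/R).
\end{equation}
Therefore $\N(0)\la h/\ell+1/R$ and $|\N(0)|_\rho\la h+R^{-1/2}$.

For \eqref{quad} it suffices, by the Schwarz lemma, to show that $|\N'(w)\tilde w|_\rho\la|\tilde w|_{1,\rho}$ on the ball $|w|_{\infty,\rho}\le\frac12\delta^{C_1}$. Let $\Im\xi=r$. The value $\N(w)(\xi)$ depends on $w$ in two ways. First, it is a holomorphic function, of size $\la1$, of the restrictions of $w$, $w_\xi$ and $hw_{\xi\xi}$ to the part of the strip within distance $4h$ from $\xi$. By the Cauchy inequality, the corresponding variation is $\la$ the supremum of $|\tilde w|+|\tilde w_\xi|+h|\tilde w_{\xi\xi}|$ over this set. The $L^2$-norm of this supremum is $\la|\tilde w|_{1,\rho}$, by the mean value inequality on discs of radius $h/N$.

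Second, $w$ enters the integrands of $\tilde U$ and $U$. Denote variations by a dot. Since $\dot\varrho=-\partial_\G\tilde w_1$, an integration by parts gives
\begin{equation}\label{Udot}
\dot{\tilde U}=\frac1{2\pi i}\int_{-1}^1\oint\frac{(\tilde w_1\partial_\G z_{s'})(\G')+\varrho(\G')\big(\dot z_{s'}(\G')-\dot z_s(\G)\big)}{(z_s(\G)-z_{s'}(\G'))^2}\,d\G'ds'.
\end{equation}
The kernel is $\la(1+|\xi-\xi'|)^{-2}$, so it defines a bounded operator in $L^2$. The same applies to $U$ and to the line $\Im\xi=-r$.
\end{proof}

The principal part of $\LL$ is expressed through the matrix
$$
A(\kappa)=\begin{pmatrix}0&a_1\\a_2&0\end{pmatrix},\qquad
a_1=\frac14\int_{-1}^1\!\int_{-1}^1e^{-\kappa|s-s'|}ds\,ds',\qquad a_2=\frac{1+e^{-2\kappa}}2-\kappa .
$$
We write $\Op(p)$ for the operator $e^{ik\xi}\mapsto p(\xi,k)e^{ik\xi}$.

\begin{lemma}\label{lin}
For $w\in\mathcal P$,
\begin{equation}\label{Lsym}
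\big\|(\LL w)^\pm+\Op\big(1_{\mp k>0}\,\mu^\pm|k|A(h\mu^\pm|k|)\big)w^\pm\big\|_{L^2}\le C\tau^{-1}|w|_\rho+O_*(h)|w|_{1,\rho},
\end{equation}
where $C$ depends only on $\rho_0$.
\end{lemma}
\begin{proof}
Since $\LL$ commutes with $*$, it is enough to consider the upper line. We differentiate \eqref{V}, \eqref{res} and \eqref{N} at $w=0$ and sort the terms. An error which is $O_*(h)$ times the local supremum of $|w|+|w_\xi|+h|w_{\xi\xi}|$ fits in \eqref{Lsym}, as in the previous proof. This allows us to ignore the variations of the poles, to evaluate all coefficients at the point $\xi$ and at $y=0$, to drop the errors in \eqref{base}, and to replace the poles by $\xi-ih\mu|s-s'|$, from which they differ by $O_*(h^2)$.

The variations of $\tilde U$ and $U$ enter $\LL w$ with a factor of size $1/|z_\G|$, and in \eqref{Udot} we may take $\dot z_s=iz_\G w_2$. By \eqref{zG}, the values of $|z_\G|$ at $\xi$ and $\xi'$ differ by a factor at most $C(1+|\xi-\xi'|/\tau)^{C\beta}$. Hence, by \eqref{chord}, the resulting kernel in the variable $\xi$ is bounded by $C|\xi-\xi'|^{-2}(|\xi-\xi'|/\tau)^{1/2}$. As $|\xi-\xi'|\ge\rho_0\tau$, these terms contribute at most $C\tau^{-1}|w|_\rho$.

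In the local terms where $w$ is not differentiated, the coefficients are bounded multiples of $\D\log z_\G$, $j^{-1}\partial_\G\log z_\G$ and their $*$-conjugates. They are $O(1/\tau)$ by \eqref{g1}.

The remaining terms are those of a flat layer with constant $z_\G$. Their dependence on $z_\G$ amounts to replacing $\partial_\G$ by $j^{-1}\partial_\G=\mu\partial_\xi$, so we compute them for $z=\G=\xi$. Let $w$ be proportional to $e^{ik\xi}$ with $k<0$, and $\kappa=h|k|$. Then $\dot\varrho=-ikw_1$ and $\dot\eta_s=w_2+is\kappa w_1$, and \eqref{res} gives
\begin{align*}
\dot{\tilde u}&=k\int_s^1\big(w_2-i(1-s'\kappa)w_1\big)e^{-\kappa(s'-s)}ds',\\
\dot u&=k\int_{-1}^s\big(w_2+i(1+s'\kappa)w_1\big)e^{-\kappa(s-s')}ds'.
\end{align*}
The first component of $\LL w$ is $\frac14\int_{-1}^1(\dot u+\dot{\tilde u})\,ds=ka_1w_2$. The second one is
$$
\frac12\sum_{s=\pm1}\Big(\frac{\dot u-\dot{\tilde u}}{2i}+isk\dot\eta_s\Big)=\frac k2(1+e^{-2\kappa})w_1-k\kappa w_1=ka_2w_1.
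$$
Finally, the modes with $k>0$ are smaller on the upper line than on the lower one by the factor $e^{-2rk}$, so they contribute at most $Cr^{-1}|w|_\rho$.
\end{proof}

\section{The linearized problem: a Carleman estimate}\label{s4}
This section contains the key step of the construction.

\begin{theorem}\label{inverse}
For every $\rho\in[\rho_0,2\rho_0]$, the operator $\D-\LL\Pi$ on the time interval $I$ has a linear right inverse $\mathcal G_\rho$ which preserves real functions and satisfies, for $v=\mathcal G_\rho f$,
\begin{equation}\label{Ginv}
\|v\|_\rho+h^{2/3}\big(\|v\|_{1,\rho}+\|\D v\|_\rho\big)\la\|f\|_\rho .
\end{equation}
\end{theorem}

We begin by passing to the real line. Write $b^+=b_1+ib_2$ and
$$
\gamma=b_2-r_t=\rho+O(\beta),\qquad \D_1=\partial_t+b_1\partial_\xi,
$$
so that
\begin{equation}\label{trace}
(\D v)^\pm=(\D_1\pm i\gamma\partial_\xi)v^\pm .
\end{equation}
Let $E=\cosh(rD)$. Then $Ev=\frac12(v^++v^-)$ and $v^\pm=(1\mp\tanh rD)Ev$. In particular, $|v|_\rho\asymp\|Ev\|_{L^2}$ and $E\D E^{-1}=\D_1+\gamma D\tanh(rD)$. We call a family of operators $\mathcal R(t)$ a {\it remainder} if
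$$
\|\mathcal R\psi\|_{L^2}\le C\tau^{-1}\|\psi\|_{L^2}+O_*(h)\|\psi\|_{H^1}
$$
with $C$ depending only on $\rho_0$. By Lemma \ref{lin},
\begin{equation}\label{model}
\begin{gathered}
E(\D-\LL\Pi)E^{-1}=\D_1+\Op(|k|M)+\text{remainder},\\
M=\gamma\,{\rm Id}+\mu A(\mu\kappa)\chi(\kappa/N),\qquad\kappa=h|k|.
\end{gathered}
\end{equation}
In the rest of this section $\mu$ stands for $\mu^+$ if $k<0$ and for $\mu^-$ if $k>0$.

For $\kappa\ge0$ the functions $a_1>0$ and $a_2$ have negative derivatives, $a_1(0)=a_2(0)=1$, and $a_2$ has a simple zero $\kappa_c\in(\frac12,1)$. For $\kappa<\kappa_c$ put
\begin{equation}\label{Ray}
\Lambda(\kappa)=\kappa\sqrt{a_1a_2}=\tfrac12\sqrt{e^{-4\kappa}-(1-2\kappa)^2}.
\end{equation}
This is Rayleigh's growth rate. The equation $\Lambda(\kappa)=\rho\kappa$ has a unique positive root $\kappa_\rho$. As $\rho\to0$, we have $\kappa_\rho\to\kappa_c$ and $\Lambda'(\kappa_\rho)\to-\infty$. We take $\rho_0$ so small that $\kappa_\rho>\frac12$ and $\kappa_\rho\Lambda'(\kappa_\rho)<-2$ for $\rho\le2\rho_0$, and fix $\kappa_{\rho_0}<\kappa_1<\kappa_2<\kappa_c$. For $0<\kappa\le\kappa_2$ the matrix $\kappa M$ has two distinct eigenvalues. One has real part at least $c\kappa$, and the other is
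$$
p=p_1+ip_2=\gamma\kappa-\Lambda(\mu\kappa).
$$
For small $\beta$, the function $p_1$ has exactly one zero $\kappa_*(\xi,t)=\kappa_\rho+O(\beta)$ in this range, and it is simple.

\begin{lemma}\label{bracket}
Let $\Theta=\D_1p_1-(\partial_\xi b_1)\kappa\partial_\kappa p_1\pm(\partial_\kappa p_2\partial_\xi p_1-\partial_\xi p_2\partial_\kappa p_1)$, with either sign. If $\rho_0$ and then $\beta$ are small enough, then $\Theta\ge\rho_0\beta/2$ at $\kappa=\kappa_*$.
\end{lemma}
\begin{proof}
In this proof the constants in $O(\E)$ may depend on $\rho_0$, and the other constants are absolute. By \eqref{g2}, $\Im\mu$ and $\tau\mu_\xi$ are $O(\E)$. Therefore the last term of $\Theta$ is $O(\E/\tau)$, and
\begin{equation}\label{Th}
\Theta=\kappa(\D_1\gamma-\gamma\partial_\xi b_1)-\Re\big[\mu\kappa\Lambda'(\mu\kappa)(\D_1\log\mu-\partial_\xi b_1)\big]+O(\E/\tau).
\end{equation}
By \eqref{trace} and \eqref{g2},
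$$
\tau(\D_1\log\mu-\partial_\xi b_1)=2\beta\Re(1+\zeta^2)^{-1}+O(\E).
$$
Since $|\Im\zeta|\le C\rho_0$, the second term of \eqref{Th}, with its sign, is at least $\tau^{-1}(\beta Y^{-2}-O(\E))$.

Next, $b_2=r\mathsf b$, where $\mathsf b=\int_0^1\Re b_\xi(\xi+i\theta r)\,d\theta$. Hence
$$
\D_1\gamma-\gamma\partial_\xi b_1=-r_{tt}+r\D_1\mathsf b+r_t(\mathsf b+\partial_\xi b_1)-r\mathsf b\,\partial_\xi b_1.
$$
Here $-r_{tt}=2\rho\beta$, and $\D_1\mathsf b$ differs from the average of $\Re\D b_\xi$ by at most $C\sup|b_{\xi\xi}|$, the supremum being over the same segment. By \eqref{g2},
$$
\tau(\D_1\gamma-\gamma\partial_\xi b_1)=2\rho\beta\tau+\rho\big(-\tfrac14+1\big)\beta^{3/2}Y^{-1/2}+O(\rho\beta Y^{-2})+O(\E).
$$
We now fix $\rho_0$ so small that the term $O(\rho\beta Y^{-2})$ is at most $\frac12\beta Y^{-2}$. As $\frac12<\kappa_*<1$, we obtain
$$
\tau\Theta\ge\rho\beta\tau+\tfrac12\beta Y^{-2}+\tfrac38\rho\beta^{3/2}Y^{-1/2}-O(\E).
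$$
For any $\epsilon>0$ we have $Y^{-3/2}\le\epsilon Y^{-1/2}+C_\epsilon Y^{-2}$. So for small $\beta$ the first two terms of $\E$ are absorbed by the second and third terms on the right. Finally, $h^{1/2}\ll\beta\tau$.
\end{proof}

Let $m$ be a large constant and
$$
P=\tau^m\big(\D_1+\Op(|k|M)\big)\tau^{-m}=\D_1+\Op(|k|M)+m/\tau.
$$
Below $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$ in $(\xi,t)$, and $\dagger$ denotes the adjoint.

\begin{proposition}\label{carl}
There is $C=C(\rho_0)$ with the following property. For every large $m$, if $\beta$ and then $h$ are small, then all smooth $\psi$ vanishing near the ends of $I$ satisfy
\begin{equation}\label{Carl}
\sqrt m\,\|\psi/\tau\|+h^{3/5}\|D\psi\|\le C\|P^\dagger\psi\|.
\end{equation}
\end{proposition}
\begin{proof}
We use the rules for products and adjoints in the symbol classes $S^n$ \cite[Section 18.1]{H}, and Calder\'on's estimate $\|[|D|,f]\|_{L^2\to L^2}\le C\|f_\xi\|_{L^\infty}$ \cite{C}. They hold uniformly in the period. By Lemma \ref{gauge} and the Cauchy inequality, the functions $\mu-1$, $\gamma-\rho$, $\tau\partial_\xi b_1$, $\tau\D_1\mu$ and $\tau\D_1\gamma$ are $O(\beta)$, together with all their derivatives $(\tau\partial_\xi)^n$. The coefficient $b_1$ itself may be large, but it will appear undifferentiated only within $\D_1$.

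Cutting off the symbol $|k|M$ for $|k|\le1/\tau$ changes the operator by a remainder. After that, it is the sum of $|k|(\gamma+\mu A(0))$, which is a uniformly bounded first order symbol in the variable $\xi/\tau$, and of a symbol of size $O_*(h)$ in $S^2$. Consequently,
$$
P^\dagger=-\D_1+\Op(|k|M^\dagger)+m/\tau+\text{remainder}.
$$
Let $\kappa_0\ll m^{-1/2}$. With smooth functions of $hD$ we split $\psi=\psi_0+\psi_1+\psi_2$, where the frequencies of the three parts satisfy $\kappa\le2\kappa_0$, $\kappa_0\le\kappa\le\frac12(\kappa_1+\kappa_2)$ and $\kappa\ge\kappa_1$, respectively. The commutators of these cut-offs with $P^\dagger$ have norm $O_*(h)$ from $H^1$ to $L^2$. Such errors, and all remainders, are absorbed by the left-hand side of \eqref{Carl}. So we may treat the three parts separately.

{\it Long waves.} Replacing $M$ by $\rho+A(0)$ changes $P^\dagger\psi_0$ by a remainder and a term of norm at most $C(\beta+\kappa_0)\|D\psi_0\|$. The matrix $\rho+A(0)$ is constant and symmetric, with eigenvalues $\rho\pm1$. Put
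$$
S=(\rho+A(0))|D|+m/\tau,\qquad \mathsf Q^2=\|S\psi_0\|^2+m\|\psi_0/\tau\|^2.
$$
Then $\|D\psi_0\|\le4\sqrt m\,\mathsf Q$. The operator $\D_2=\D_1+\frac12\partial_\xi b_1$ is antisymmetric, and Calder\'on's estimate gives
\begin{align*}
\|(S-\D_2)\psi_0\|^2&\ge\|S\psi_0\|^2+([\D_2,S]\psi_0,\psi_0)\\
&\ge\mathsf Q^2-C\beta\|D\psi_0\|\,\|\psi_0/\tau\|\ge\tfrac12\mathsf Q^2.
\end{align*}
The neglected terms are at most $C\big((\beta+\kappa_0)\sqrt m+m^{-1/2}\big)\mathsf Q$. This proves \eqref{Carl} for $\psi_0$.

{\it Intermediate waves.} Here $M$ is diagonalized by a smooth matrix which is bounded together with its inverse. Up to errors $O_*(\|\psi_1\|)$, we are reduced, for each sign of $k$, to scalar operators $S-\mathsf D$. The symmetric operator $S$ has as its principal symbol $h^{-1}$ times the real part of an eigenvalue of $\kappa M$. The antisymmetric operator $\mathsf D$ consists of $\D_2$ and the contribution of the imaginary part. For a scalar component $\varphi$,
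$$
\|(S-\mathsf D)\varphi\|^2\ge\|S\varphi\|^2+([\mathsf D,S]\varphi,\varphi).
$$
For the eigenvalue with positive real part, the first term is at least $ch^{-2}\|\varphi\|^2$ and the second is $O_*(h^{-1})\|\varphi\|^2$. For the eigenvalue $p$ we have $[\mathsf D,S]=h^{-1}\Op(\Theta)+O_*(1)$. As $\kappa_*$ is a simple zero, $\Theta=\Theta|_{\kappa=\kappa_*}+\Theta_1p_1$, where the symbol $\Theta_1$ and its derivatives in $(\xi,\kappa)$ are $\la1$. By Lemma \ref{bracket}, the right-hand side is at least
$$
\|S\varphi\|^2+\frac{\rho_0\beta}{2h}\|\varphi\|^2-O_*\big(\|S\varphi\|\,\|\varphi\|+\|\varphi\|^2\big)\ge\frac{\rho_0\beta}{4h}\|\varphi\|^2.
$$
Thus $\|\psi_1\|\la h^{1/2}\|P^\dagger\psi_1\|$, which implies \eqref{Carl} for $\psi_1$.

{\it Short waves.} By \eqref{Ray}, $(a_1a_2)(\mu\kappa)=(a_1a_2)(\kappa)+O(\beta)$ uniformly in $\kappa$. For $\kappa\ge\kappa_1$ we have $(a_1a_2)(\kappa)\le(a_1a_2)(\kappa_1)<\rho_0^2$. Hence both eigenvalues of $M$ have real part at least $c>0$, while $|M|\le CN$. The Hermitian matrix
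$$
Q=\int_0^\infty e^{-sM}e^{-sM^\dagger}ds
$$
solves $MQ+QM^\dagger={\rm Id}$, and $Q$ and $\D_1Q$ are of size $\la1$ in $S^0$. We multiply $P^\dagger\psi_2$ by the symmetric part of $\Op(|k|Q)$ applied to $\psi_2$ and take the real part. This gives
$$
\|D\psi_2\|^2\la\|P^\dagger\psi_2\|\,\|D\psi_2\|+\|\psi_2\|\,\|D\psi_2\|.
$$
Since $\|\psi_2\|\le Ch\|D\psi_2\|$, we get $\|D\psi_2\|\la\|P^\dagger\psi_2\|$, and the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
Let $W=1+h^{2/3}\partial_\xi$. The commutator $[W,P]$ is obtained by differentiating the symbol in $\xi$, so the adjoint of $WPW^{-1}-P=[W,P]W^{-1}$ is a remainder. For large $m$, estimate \eqref{Carl} therefore gives
$$
\sqrt m\,\|W^\dagger\psi/\tau\|\le C\|(WPW^{-1})^\dagger\psi\|.
$$
Consequently, the functional $(WPW^{-1})^\dagger\psi\mapsto(W^\dagger\psi,f)$ has norm at most $Cm^{-1/2}\|\tau f\|$. We represent it by an element $Wv$ of the closure of its domain. Then $v$ depends linearly on $f$, $Pv=f$, and $\|Wv\|\le Cm^{-1/2}\|\tau f\|$.

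The remainder $\mathcal R$ in \eqref{model} satisfies $\|\tau\mathcal Rv\|\le C\|Wv\|$. We fix $m=m(\rho_0)$ large and obtain a right inverse of $P+\mathcal R$ by a Neumann series. Removing the weight $\tau^m$ costs a factor $\delta^{-m}\la1$. After conjugation with $E$ we get a right inverse $\mathcal G$ satisfying \eqref{Ginv}, where the bound for $\D v$ follows from the equation and \eqref{quad}. It remains to put $\mathcal G_\rho f=\frac12(\mathcal Gf+(\mathcal Gf^*)^*)$.
\end{proof}

\section{Thin layers: the inviscid case}\label{s5}
We now solve the equations of the layer with truncated frequencies. A small forcing term is included, because it will be needed to accommodate the viscosity. From now on $r$ corresponds to $\rho=\rho_0$.

\begin{theorem}\label{euler}
For $\|f\|_{\rho_0}\le h^5$, the equation
\begin{equation}\label{trunc}
\D v=\N(\Pi v)+f,\qquad t\in I,
\end{equation}
has a solution $v$ which depends holomorphically on $f$, is real for real $f$, and satisfies
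$$
\|v\|_{1,\rho_0}+\|\D v\|_{\rho_0}+\sup_{t\in I}|\Pi v|_{\infty,\rho_0}\la h .
$$
Moreover, if $\eta=\eta[\Pi v]$ and $c_\pm=V^\G[\eta]|_{y=\eta_\pm}$, then
\begin{equation}\label{cpm}
|c_\pm\pm j^{-1}|+|\partial_\xi(c_\pm\pm j^{-1})|\la h\quad\text{for }|\Im\xi|\le r+2h^2 .
\end{equation}
\end{theorem}
\begin{proof}
Multiplying \eqref{trace} by $\overline{v^\pm}$ and using $|\partial_\xi b_1|\le C/\tau$, we see that
\begin{equation}\label{supt}
\sup_{t\in I}|v|_\rho\la\|v\|_{1,\rho}+\|\D v\|_\rho .
\end{equation}
Let $\mathcal Q(v)=\N(\Pi v)-\N(0)-\LL\Pi v$. We first improve the approximation. Put $\rho^{(n)}=(2-n/8)\rho_0$ and $v^0=0$, and define
$$
e^n=\N(\Pi v^n)-\D v^n,\qquad v^{n+1}=v^n+\mathcal G_{\rho^{(n)}}e^n,\qquad 0\le n\le3.
$$
The next error is $e^{n+1}=\mathcal Q(v^{n+1})-\mathcal Q(v^n)$. We use only the bound for $\|v\|_\rho$ in \eqref{Ginv}. On a strip which is narrower by $c\tau$, every derivative costs a factor $\la1$. So, by the linear equation and \eqref{supt},
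$$
\|v^{n+1}-v^n\|_{1,\rho^{(n+1)}}+\sup_{t\in I}|\Pi(v^{n+1}-v^n)|_{\infty,\rho^{(n+1)}}\la\|e^n\|_{\rho^{(n)}}.
$$
Lemma \ref{nonlin} now gives $\|e^n\|_{\rho^{(n)}}\la h^{n+1}$ for $n\le4$ by induction.

We look for $v=v^4+\tilde v$, where
$$
\tilde v=\mathcal G_{\rho_0}\big(e^4+f+\mathcal Q(v^4+\tilde v)-\mathcal Q(v^4)\big),\qquad \|\tilde v\|_{1,\rho_0}+\|\D\tilde v\|_{\rho_0}\le h^4 .
$$
On this ball $\sup_t|\Pi\tilde v|_{\infty,\rho_0}\la h^{5/2}$, by \eqref{supt} and the Bernstein inequality. By \eqref{quad} and \eqref{Ginv}, the right-hand side has Lipschitz constant $O_*(h^{1/3})$, and its norm at $\tilde v=0$ is $O_*(h^{13/3})$. The contraction principle gives the solution and its holomorphic dependence on $f$.

For $v^4$ in place of $v$, estimate \eqref{cpm} follows from \eqref{base}, Lemma \ref{cont} and the Cauchy inequality in the wider strip with $\rho=\rho^{(4)}$. Adding $\tilde v$ changes $c_\pm$ by $O_*(h^{5/2})$ for $|\Im\xi|\le r+h/N$, and hence its derivative by $O_*(h^{3/2})$ for $|\Im\xi|\le r+2h^2$.
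\end{proof}

\section{Thin layers: the viscous case}\label{s6}
In this section we pass to exact solutions of
\begin{equation}\label{NSnu}
\partial_tU+(U,\nabla_x)U=\nu(t)\Delta_xU+\nabla_xp,\qquad\divv U=0,\qquad t\in I .
\end{equation}
The constant $\beta$ is now fixed. The viscosity is allowed to depend on time in view of Corollary \ref{cor}.

\begin{theorem}\label{visc}
There is $K\ge1$ such that, for all small $h$ and every continuous $\nu:I\to(0,h^{3K}]$, equation \eqref{NSnu} has a solution with the following properties. The field $U(-1)$ is the Biot--Savart field of a compactly supported Lipschitz vorticity, $0\le\rot U\le1/h$,
\begin{equation}\label{small}
\|U(t)\|_{L^\infty}\le C\log(1/h)\quad\text{for }-1\le t\le-\tfrac14,
\end{equation}
and there is a disc $B$ of radius at least $h$ such that
\begin{equation}\label{big}
\frac1{|B|}\int_B|U(-\delta,x)|\,dx\ge h^{-\beta^2/2}.
\end{equation}
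\end{theorem}
\begin{proof}
{\it Step 1. Equations for the level curves.} Let $\eb=h^K$, and let $dF(\lambda)$ be the probability measure on $J=[-1/h,1/h]$ with density proportional to $e^{-\lambda^2/2}$. We smooth the edges of the layer by taking an average of nested layers:
\begin{equation}\label{omega}
\omega=\frac1h\int_J1_{\{\eta_-^\lambda<y<\eta_+^\lambda\}}\,dF(\lambda),\qquad \eta_\pm^\lambda=\eta_\pm+\eb\theta_\pm(\G,\lambda,t),\qquad\eta=\eta[w],
\end{equation}
where $\pm\partial_\lambda\theta_\pm>0$. In each of the two edges, $\lambda$ is a function of position and $h\omega=1-F(\lambda)$. Since $F''=-\lambda F'$, the vorticity equation in the edges is equivalent to
\begin{equation}\label{level}
\D\eta_\pm^\lambda=\Fl(V_\omega,\eta_\pm^\lambda)+\nu\mathcal V_\pm,\qquad
\mathcal V_\pm=-\partial_\lambda\eta_\pm^\lambda\,\big(\Delta_x\lambda-\lambda|\nabla_x\lambda|^2\big).
\end{equation}
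Here $V_\omega$ is the field \eqref{V} generated by $\omega$. By the chain rule, $\mathcal V_\pm$ is a polynomial in $\lambda$, $1/\partial_\lambda\eta_\pm^\lambda$ and the first and second derivatives of $\eta_\pm^\lambda$. Its coefficients come from the metric of the coordinates $X$ and are holomorphic in $(\G,y)$. Each of its terms is of order at most $\eb^{-1}$.

Let $\hat V=\int_JV[\eta^{\lambda'}]\,dF(\lambda')$, where the interior fields are continued as in Lemma \ref{cont}. The curve $\eta_\pm^\lambda$ lies inside the layers with $\lambda'>\lambda$ and outside the others. So on this curve
$$
V_\omega=\hat V+\int_{-1/h}^\lambda(V_\pm-V)[\eta^{\lambda'}]\,dF(\lambda').
$$
Recall that $(V_\pm-V)[\eta^{\lambda'}]$ vanishes on $\eta_\pm^{\lambda'}$. Using \eqref{flux}, we see that \eqref{level} follows from the system
\begin{equation}\label{sys}
\D w=\N(w)+\Psi,\qquad \D\theta_\pm+\partial_\G(c_\pm\theta_\pm)=\Psi_\pm,
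\end{equation}
where $c_\pm=V^\G[\eta]|_{y=\eta_\pm}$, $\Psi=\N(w;\hat V)-\N(w)$ and
\begin{multline*}
\Psi_\pm=\frac\nu\eb\mathcal V_\pm-\frac1\eb\,\partial_\G\Big\{\int_{\eta_\pm}^{\eta_\pm^\lambda}(\hat V^\G-c_\pm)\,dy\\
+\int_{-1/h}^\lambda\int_{\eta_\pm^{\lambda'}}^{\eta_\pm^\lambda}(V_\pm-V)^\G[\eta^{\lambda'}]\,dy\,dF(\lambda')\Big\}.
\end{multline*}
These expressions make sense for complex $\xi$ and $\lambda$, with integration along segments. Both integrals in braces are quadratic in $\eb$, and $\nu\le\eb^3$.

{\it Step 2. Iteration.} For $0\le n\le h^{-2}+2$ let $d_n=2h^2-nh^4$ and
$$
\mathcal O_n=\{t\in I,\ |\Im\xi|<r+d_n,\ \operatorname{dist}(\lambda,J)<d_n\}.
$$
Let $\mathcal X_n$ be the space of triples $\mathbf f=(f,f_+,f_-)$, where the $f_\pm$ are bounded and continuous on $\mathcal O_n$, holomorphic in $(\xi,\lambda)$ and periodic in $\xi$. Its norm is $\|f\|_{\rho_0}+\sum_\pm\sup_{\mathcal O_n}|f_\pm|$.

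Given $\mathbf f$ of norm at most $h^5$, take $v$ from Theorem \ref{euler}, put $w=\Pi v$, and solve
$$
\D\theta_\pm+\partial_\G(c_\pm\theta_\pm)=f_\pm,\qquad\theta_\pm\big|_{t=-1}=\pm\lambda
$$
along complex characteristics. Their velocity $b+\mu jc_\pm$ in the variable $\xi$ has imaginary part $O(\beta)$ by \eqref{g1} and \eqref{cpm}, whereas $r_t\le-\rho_0/2$. So backward characteristics stay in $\mathcal O_n$. Also $|\partial_\G c_\pm|\le C/\tau$. Therefore
$$
\theta_\pm=\pm\lambda\mathcal J_\pm(\xi,t)+O_*(h^5)\ \text{ on }\mathcal O_n,\qquad |\mathcal J_\pm|+|\mathcal J_\pm|^{-1}\la1,
$$
and $\mathcal J_\pm>0$ for real data. If we shrink $\mathcal O_n$ by a fixed fraction of $h^4$, each derivative costs $Ch^{-4}$. In particular, $\partial_\lambda\theta_\pm=\pm\mathcal J_\pm+O_*(h)$ does not vanish.

Next, $\eta^\lambda-\eta\la\eb/h$. For large $K$, Lemma \ref{cont} and the Cauchy inequality in $\xi$, $s$ and $\eta$ show that the map $\mathbf f\mapsto(\Psi,\Psi_+,\Psi_-)$ is holomorphic from the ball of radius $h^5$ in $\mathcal X_n$ to $\mathcal X_{n+1}$, and that it is bounded by $\eb h^{-K_0}$ with $K_0$ independent of $K$ and $n$. We fix $K\ge K_0+6$. The map then takes values in the ball of radius $h^6$. By the Cauchy inequality again, its Lipschitz constant on that ball, from $\mathcal X_n$ to $\mathcal X_{n+1}$, is at most $Ch<1/e$.

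We iterate this map $\lceil h^{-2}\rceil$ times, starting from zero. We obtain a real triple $\mathbf f$ which differs from its image by at most $e^{-1/h^2}$. Its functions $\theta_\pm$ satisfy $\pm\partial_\lambda\theta_\pm>0$, so \eqref{omega} is defined.

{\it Step 3. The error.} Call a quantity {\it negligible} if it is at most $e^{-c/(\delta h)}$ in $L^2(I)$. Multiplication by a fixed power of $h^{-1}$ preserves this property. The function $v$ solves \eqref{trunc}, and its substitution by $w=\Pi v$ in the left-hand side produces the error $\D(1-\Pi)v$. The norms $\|v\|_{\rho_0}$ and $\|\partial_tv\|_{\rho_0}$, and the coefficient $b$, are bounded by a power of $h^{-1}$. On the real axis, frequencies $|k|\ge N/h$ gain the factor $e^{-r|k|}$, and $rN/h\ge\rho_0/(2\delta h)$. Hence this error and its $\xi$-derivative are negligible for real $\xi$. Thus \eqref{level} holds on the real level curves up to a negligible error.

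Outside the edges $\omega$ is locally constant. On the four curves $\lambda=\pm1/h$ it is continuous, and the jump of its gradient contains the negligible factor $F'(1/h)$. Let $U_\omega$ be the Biot--Savart field of $\omega$. We conclude that
$$
\partial_t\omega+(U_\omega,\nabla_x)\omega-\nu\Delta_x\omega
$$
is negligible in $H^{-1}(\R^2)$. The diameter of the support of $\omega$ and its Lipschitz norm are bounded by a power of $h^{-1}$. In particular, $\frac d{dt}\int\omega\,dx$ is negligible. We subtract from $\omega$ a negligible multiple of a fixed bump function, vanishing at $t=-1$, so that the integral becomes constant. The new residual is negligible, has zero mean and has support of polynomial diameter. It is therefore the curl of a field which is negligible in $L^2(\R^2)$.

The corresponding velocity $U_{\rm ap}$ thus solves \eqref{NSnu} with a negligible force. The standard logarithmic estimate for the Biot--Savart law gives $\|\nabla_xU_{\rm ap}\|_{L^\infty}\le Ch^{-1}\log(1/h)$. Let $U$ be the solution of \eqref{NSnu} with $U(-1)=U_\omega(-1)$. By the energy estimate for the difference,
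\begin{equation}\label{close}
\sup_{t\in I}\|U-U_{\rm ap}\|_{L^2(\R^2)}\le\exp\Big(\frac{C\log(1/h)}h-\frac c{\delta h}\Big)\le e^{-1/h}.
\end{equation}
The maximum principle gives $0\le\rot U\le1/h$. For divergence free fields $\|\cdot\|_{L^\infty}^2\le C\|\cdot\|_{L^2}\|\rot\cdot\|_{L^\infty}$, so $\|U-U_\omega\|_{L^\infty}\le1$ on $I$.

{\it Step 4. The size of the velocity.} The vorticity $\omega$ is an average of measures $2\varrho\,d\G$, with $\frac12\le\varrho\le2$, on curves satisfying \eqref{chord}. Recall that $\Re q>0$. For $\tau\ge\frac14$, the integral of $\omega$ over any disc of radius $\mathsf r$ is therefore at most $C\min\{\mathsf r^2/h,\mathsf r,R\}$. Summing the Biot--Savart integral over dyadic annuli, we obtain \eqref{small}.

At $\tau=\delta$, the part $|\G|\le\delta^a$ of the layer has circulation at least $\delta^a$. By \eqref{chord}, it lies in a disc of radius $\mathsf r=C\delta^{a(1+\Re q)}$. Let $B$ be the concentric disc of radius $2\mathsf r$. Testing $\rot U_\omega=\omega\ge0$ with a cut-off function, we get $\delta^a\le C\mathsf r^{-1}\int_B|U_\omega|\,dx$. So the mean of $|U_\omega|$ over $B$ is at least $c\delta^{-a\Re q}$. Since $a\Re q=\beta+O(\beta^2)$, this gives \eqref{big}.
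\end{proof}

\section{Classical and damped Navier--Stokes problems: lower bounds}\label{s7}
To return to \eqref{NS}, let $\mathsf a(t)$ be a positive Lipschitz function on $[0,T]$ and set
\begin{equation}\label{scale}
L=\frac1{1-\delta}\int_0^T\mathsf a\,dt,\qquad t'=-1+\frac1L\int_0^t\mathsf a,\qquad u(t,x)=\mathsf a(t)U(t',x/L).
\end{equation}
If $U$ solves \eqref{NSnu} with $\nu(t')=1/(L\mathsf a(t))$, then $u$ solves \eqref{NS} with $g=(\mathsf a'+\alpha\mathsf a)U(t',x/L)$. Theorem \ref{visc} applies if $L\mathsf a\ge h^{-3K}$. If also $hL\ge1$, it gives
\begin{equation}\label{gain}
\begin{gathered}
\|u(0)\|_{L^\infty}\le C\mathsf a(0)\log(1/h),\qquad\|\rot u(0)\|_{L^\infty}\le\frac{\mathsf a(0)}{hL},\\
\|u(T)\|_{L^2_b}\ge c\,\mathsf a(T)h^{-\beta^2/2}.
\end{gathered}
\end{equation}
We put $\sigma=\beta^2/(20K)$.

\begin{proposition}\label{fixedT}
Let $\alpha=0$ and $g=0$. For every large $T$ there is a divergence free $u_0^T\in C_0^\infty(\R^2)$ such that $\|u_0^T\|_{L^\infty}\le T^{-\sigma}$ and the corresponding solution satisfies $\|u^T(T)\|_{L^2(B_0^1)}>T^\sigma+1$.
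\end{proposition}
\begin{proof}
Take $h=T^{-1/(4K)}$ and $\mathsf a\equiv h^{\beta^2/4}=T^{-5\sigma/4}$. After a translation, \eqref{gain} gives both inequalities with room to spare. The initial velocity is continuous and is $O(1/|x|)$ at infinity. By cutting off and mollifying its stream function, we approximate it uniformly by divergence free fields from $C_0^\infty$. It remains to use the continuous dependence of solutions on the data in $L^\infty$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\alpha=0$ and $g=0$. There is a divergence free $u_0\in C_b^\infty(\R^2)$, tending to zero as $|x|\to\infty$, such that the solution of \eqref{NS} satisfies $\|u(t)\|_{L^2_b}\ge t^\sigma$ for all sufficiently large $t$.
\end{theorem}
\begin{proof}
We first note that distant parts of the data interact weakly. Let $u_1$ and $u_2$ be solutions whose initial data are bounded by one and coincide for $|x-x_0|\le d$. By \eqref{upper}, they are bounded by $C(1+t)$. The kernel of $e^{t\Delta}\mathbb P\divv$, where $\mathbb P$ is the Leray projector, is bounded by $C(\sqrt t+|x|)^{-3}$. The Gronwall inequality for $\sup_x(1+|x-x_0|)^{-1/2}|u_1-u_2|$ therefore gives
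\begin{equation}\label{far}
\sup_{t\le T}\|u_1(t)-u_2(t)\|_{L^2(B^1_{x_0})}\le C_Td^{-1/2}.
\end{equation}

By Proposition \ref{fixedT} and continuity in time, every $T\ge T_0$ has an open neighborhood $I_T\subset(T-1,T+1)$ on which $\|u^T(t)\|_{L^2(B^1_0)}>t^\sigma+1$. Choose $T_n\to\infty$ such that the intervals $I_{T_n}$ cover $[T_0,\infty)$. Choose $d_n$ such that $u_0^{T_n}$ is supported in $|x|<d_n$ and $C_{T_n+1}d_n^{-1/2}\le1$. Finally, take points $x_n$ for which the discs $|x-x_n|\le d_n$ are disjoint, and put
$$
u_0(x)=\sum_nu_0^{T_n}(x-x_n).
$$
This field is continuous, bounded by one and tends to zero at infinity. By \eqref{far}, the solution satisfies $\|u(t)\|_{L^2(B^1_{x_n})}\ge t^\sigma$ for $t\in I_{T_n}$. Hence $\|u(t)\|_{L^2_b}\ge t^\sigma$ for all $t\ge T_0$. The field $u(1)$ belongs to $C_b^\infty$ and still tends to zero at infinity, so we may take it as the new initial velocity.
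\end{proof}

\begin{corollary}\label{cor}
{\rm (i)} Let $\alpha>0$ and $g=0$. For every large $M$ there is a solution of \eqref{NS} with
$$
\|u_0\|_{L^\infty}+\|\rot u_0\|_{L^\infty}\le M,\qquad\|u(1)\|_{L^2_b}\ge M^{1+\sigma}.
$$
{\rm (ii)} Let $\alpha=0$. For every large $T$ there are divergence free fields $u_0(x)$ and $g(t,x)$, bounded by one together with their curls, such that $\|u(T)\|_{L^2_b}\ge T^{1+\sigma}$.
\end{corollary}
\begin{proof}
For (i), use \eqref{gain} with $T=1$, $h=M^{-1/(4K)}$ and $\mathsf a=Mh^{\beta^2/4}e^{-\alpha t}$. For (ii), take $h=T^{-1/(4K)}$ and $\mathsf a=h^{\beta^2/4}(1+\min\{t,T/2\})$. The force acts only while $t'\le-\frac12$, so it is bounded by one due to \eqref{small}. Its curl is at most $1/(hL)$.
\end{proof}

\begin{remark}
By (i), the function $Q$ in the dissipative estimate $\|u(t)\|_{L^2_b}\le Q(\|u_0\|_{L^2_b})e^{-ct}+C_g$ of \cite{Z} has to grow at least like a power greater than one. The force in (ii) depends on time and on $T$, so the question raised in \cite{Z} about superlinear growth under a fixed stationary force is not settled here. For the unforced problem, Theorem \ref{main} and \eqref{upper} show that
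$$
\sup_{u_0\in L^\infty}\ \limsup_{t\to\infty}\frac{\log\|u(t)\|_{L^\infty}}{\log t}\in(0,1].
$$
We do not know the value of this number.
\end{remark}

\section{Appendix: The self-similar profile}
\begin{proof}[Proof of Proposition \ref{profile}]
Let $H_\theta$ be the space of holomorphic functions on $\Sigma$ with the norm $\sup(1+|\zeta|)^\theta|f|$. For small $q\in\C$ and a small odd $\varphi\in H_{3/2}$, define an odd function $Z$ by
$$
Z'(0)=1,\qquad Z''/Z'=\phi:=\frac{q\zeta}{1+\zeta^2}+\varphi .
$$
Estimates \eqref{chord0} and \eqref{Bdecay} hold for it, with $\beta$ replaced by $|q|+\|\varphi\|$. For $a=(1+2\Re q)^{-1}$ the powers of $\tau$ in the equation for $z^0$ cancel, and it becomes
$$
\Phi(q,\varphi):=\zeta\phi^*-\bar q-\frac{\partial_\zeta\B(Z)}{aZ^{*\prime}}=0 .
$$
We have $\zeta\phi^*-\bar q=\zeta\varphi^*-\bar q/(1+\zeta^2)$. So, by \eqref{Bdecay}, $\Phi$ takes values in the even functions of $H_{1/2}$. If $(q,\varphi)$ and $(\bar q,\varphi^*)$ are regarded as independent variables, $\Phi$ is locally bounded and holomorphic. Hence it is real analytic near the origin, and $\Phi(0,0)=0$.

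A function $f\in H_{1/2}$ is the sum of its Cauchy integrals $f_+$ and $f_-$ over $C_-$ and $C_+$. They belong to $H_{1/2}$ and extend to decaying holomorphic functions in the upper and lower half-planes, respectively. Let $\mathcal Hf=-i(f_+-f_-)$ be the Hilbert transform. Linearizing the derivative of \eqref{BR} at $Z=\zeta$ and integrating by parts twice, we get $-\phi+2\phi_+=i\mathcal H\phi$. Write
$$
\phi=(1-i)\phi_1+(1+i)\phi_2,\qquad q=(1-i)q_1+(1+i)q_2
$$
with real $\phi_k$ and $q_k$. Then the differential of $\Phi$ at the origin is
$$
(1+i)\big[(\zeta-\mathcal H)\phi_1-q_1\big]+(1-i)\big[(\zeta+\mathcal H)\phi_2-q_2\big],
$$
where $(\zeta\mp\mathcal H)f=(\zeta\pm i)f_++(\zeta\mp i)f_-$.

This operator has a bounded right inverse. Indeed, let $f\in H_{1/2}$ be real and even, and let $f_0=f_+(i)=f_-(-i)$, which is a real number. The first bracket equals $f$ for
$$
\phi_1=\frac{f_+}{\zeta+i}+\frac{f_-}{\zeta-i},\qquad q_1=0,
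$$
and the second one equals $f$ for
$$
\phi_2=\frac{f_+-f_0}{\zeta-i}+\frac{f_--f_0}{\zeta+i},\qquad q_2=-2f_0 .
$$
In both cases $\phi_k-q_k\zeta/(1+\zeta^2)$ is a real odd element of $H_{3/2}$.

Finally, $(\zeta-\mathcal H)\frac\zeta{1+\zeta^2}=1$, so the vector $(q,\varphi)=(1-i,0)$ lies in the kernel of the differential. By the implicit function theorem, the equation $\Phi=0$ has a curve of solutions $(q,\varphi)=\beta(1-i,0)+O(\beta^2)$, and the proposition is proved.
\end{proof}

\end{document}
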